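\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{ITheorem}{Theorem}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ST}[1]{\mathbf{S}_{#1}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\psb}[1]{[\![#1]\!]}
\newcommand{\lsb}[1]{(\!(#1)\!)}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{Iterated root invariants of powers of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We follow the iterated Mahowald root invariants of powers of $2$ through
arbitrarily many chromatic layers. For each $n$ there is an infinite
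arithmetic progression of integers $t$ for which the $n$--fold root
invariant of $2^{t}$ contains a $v_{n}$--periodic element detected by the
Greek letter class $\alpha^{(n)}_{t}$. The elements are built from the
fundamental classes of the spaces $K(\Z/2,n)$, and the Tate spectra of the
telescopic spheres carry one height to the next.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries and notation}

All spectra are localized at $2$. Let $C$ be the group of order two and
$\sigma$ its sign representation. For a spectrum $X$ with $C$--action put
\[
F^{N}X=F(S^{N\sigma},X)^{hC},\qquad tX=\colim_{N\to-\infty}F^{N}X .
\]
Thus $tX$ is the Tate spectrum. There are cofibre sequences
\[
F^{N+1}X\longrightarrow F^{N}X\overset{\ell}{\longrightarrow}\Sigma^{-N}X ,
\]
and we call $\ell(w)$ the \emph{leading term} of $w$. An unspecified action is
trivial. In that case the cofibre of $F^{N}X\to tX$ is
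$\Sigma P_{-N}\wedge X$, where $P_{-N}=\R P^{\infty}_{-N}$, and $tX$ is the
inverse limit of these spectra \cite{GM}.

By Lin's theorem \cite{Lin}, $tS$ is the $2$--completion of the sphere. If
$0\neq\alpha\in\pi_{k}S$, there is a largest $N$ for which $\alpha$ lifts to
$\pi_{k}F^{N}S$. The \emph{root invariant} $R(\alpha)$ is the coset, in the
$(k+N)$--stem, of leading terms of such lifts \cite{MR}.

Call a class in $\pi_{k+N}X$ \emph{$N$--negligible} if it is the leading term
of an element of $\pi_{k}F^{N}X$ which vanishes in $\pi_{k}tX$. For trivial
actions this says that the class dies on the bottom cell of
$P_{-N-1}\wedge X$. Directly from the definitions:
\begin{equation}\label{criterion}
\text{if $w\in\pi_{k}F^{N}S$ lifts $\alpha$ and $\ell(w)$ is not
$N$--negligible, then $\alpha\ne0$ and $\ell(w)\in R(\alpha)$.}
\end{equation}

We use the Araki generators $v_{i}\in BP_{*}$, with $v_{0}=2$,
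$|v_{i}|=2^{i+1}-2$ and $I_{n}=(v_{0},\dots,v_{n-1})$. The Greek letter class
$\alpha^{(n)}_{t}$ is the image of $v_{n}^{t}\in BP_{*}/I_{n}$ under the $n$
connecting homomorphisms of the sequences
$BP_{*}/I_{i}\to BP_{*}/I_{i}\to BP_{*}/I_{i+1}$; see \cite{MRW}. It lies on
the $n$--line of the Adams--Novikov spectral sequence, in stem
$n+(t-1)|v_{n}|$. For $n=1,2,3$ these are $\alpha_{t}$, $\beta_{t}$ and
$\gamma_{t}$.

Write $L^{f}_{n}$ for finite localization away from the finite spectra of type
greater than $n$, and $C_{n}$ for the fibre of $S\to L^{f}_{n}S$. Put
\[
M_{n}=L^{f}_{n}C_{n-1},\qquad \ST{n}=L_{T(n)}S .
\]

\subsection{History}

The Tate construction lowers chromatic height. This emerged from work of
Mahowald and Shick \cite{MS} and of Hovey and Sadofsky \cite{HoSa}, and Kuhn
\cite{Kuhn} proved the telescopic form. Ando, Morava and Sadofsky \cite{AMS}
made the phenomenon explicit by decomposing a completion of $tE(n)$ into
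copies of $E(n-1)$, and by constructing a Chern character from height $n$ to
height $n-1$.

The root invariant runs in the opposite direction, so it is expected to raise
height. Mahowald and Ravenel \cite{MR} proposed to take the iterated root
invariants $R^{n}(p^{t})$ as ``homotopy Greek letter elements''. These exist
at all primes and heights, and they are never zero. The expectation is that
they are $v_{n}$--periodic and reproduce the classes $\alpha^{(n)}_{t}$ when
those survive. The proposal matters most at $p=2$, where the Smith--Toda
complex $V(1)$ already fails to exist.

The evidence has come from low heights. Mahowald and Ravenel computed
$R(p^{t})$. They and Sadofsky \cite{Sad} showed that
$\beta_{t}\in R(\alpha_{t})$ for $p\geq5$. Behrens \cite{Be1,Be2} made
computations at the primes $3$ and $2$, and Quigley \cite{Q} studied an
approximation based on $\mathit{tmf}$. At $p=2$ some restriction on $t$ is
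unavoidable. The class $\alpha_{3}$ does not survive, and the root invariant of
$\mu_{9}$ lies in stem $23$ although $\beta_{5}$ lies in stem $26$ \cite{Be2}.

The closest earlier work at general height is that of Behrens and Carlisle
\cite{BC}. They explained how equivariant self-maps would make a divided Greek
letter element a root invariant of one of the preceding height, subject to a
further condition on the resulting equivariant class. Burklund, Hausmann, Levy
and Meier \cite{BHLM} have since constructed such self-maps. We use that
mechanism here. To iterate it we need equivariant classes which fit together at
all heights, and we need to prove that their leading terms are not negligible.

\subsection{Results}

Our aim is Theorem \ref{it:main}, which confirms the expectation of Mahowald
and Ravenel at $p=2$, through any given height, for infinitely many $t$.

The $T(n)$--localization of $\Sigma^{\infty}K(\Z/2,n)$ is $\ST{n}$. So the
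fundamental class gives an element $\xi_{n}\in\pi_{n}M_{n}$. Cup product with
the generator of $H^{1}(BC;\Z/2)$ relates consecutive Eilenberg--Mac\,Lane
spaces, and it relates $\xi_{n}$ to $\xi_{n+1}$ up to an idempotent in a Tate
spectrum. Section \ref{sec:idempotents} disposes of the idempotent.

\begin{ITheorem}[Theorem \ref{connected}]
For $n\geq1$, the only idempotents in $\pi_{0}L_{T(n)}t\ST{n+1}$ are $0$ and
$1$.
\end{ITheorem}

Sections \ref{sec:EM} and \ref{sec:families} carry out the comparison, and move
it into the homotopy of the sphere by periodicity.

\begin{ITheorem}[Theorem \ref{lifts}]
Let $n\geq1$. When $t-1$ is positive and sufficiently divisible,
$\alpha^{(n)}_{t}$ is a permanent cycle representing an element $g_{n}(t)$ of a
$v_{n}$--periodic family. There is a stable $C$--map between representation
spheres with geometric fixed points $g_{n}(t)$ and underlying map
$g_{n+1}(t)$.
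\end{ITheorem}

It remains to show that $g_{n+1}(t)$ is not negligible. After
$K(n+1)$--localization the index $t$ may be negative. In section
\ref{sec:negative} we prove that the low cohomology of the stabilizer group
vanishes in very negative degrees, which leaves no room for differentials. This
step rests on recent theorems from \cite{BMR,Huang,OAI}, stated there. Section
\ref{sec:root} returns to positive $t$ by a compactness argument.

\begin{ITheorem}[Theorem \ref{main}]\label{it:main}
For every $n\geq1$ there is an infinite arithmetic progression of integers $t$
for which
\[
g_{1}(t)\in R(2^{t}),\quad g_{2}(t)\in R(g_{1}(t)),\quad\dots,\quad
g_{n}(t)\in R(g_{n-1}(t)).
\]
For these $t$ and $1\le i\le n$, the element $g_{i}(t)$ has order two and is
detected by $\alpha^{(i)}_{t}$. It maps to zero in $L_{i-1}S$ and has nonzero
image in $L_{K(i)}S$.
\end{ITheorem}

In fact there is a $K$ such that every infinite arithmetic progression of
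positive integers congruent to $1$ modulo $K$ contains such a progression. The
moduli are not made explicit. We do not treat odd primes, where the fundamental
class of $K(\Z/p,n)$ lies in a twist of the telescopic sphere.

\section{Idempotents in Tate cohomology}\label{sec:idempotents}

Fix $n\geq1$ and put $h=n+1$. Let $\F$ be the field with $2^{nh}$ elements, and
let $E$ be the Lubin--Tate spectrum of the Honda law of height $h$ over $\F$.

\subsection{Lattices in the homotopy of $tE$}

We have $\pi_{*}tE=E_{*}\lsb{x}/[2](x)$ with $|x|=-2$; see
\cite[Lemma 2.1]{AMS}. For $0\leq i\leq n$ put
\[
R_{i}=(E_{*}/I_{i})\psb{x}\big/\bigl([2](x)/x^{2^{i}}\bigr).
\]
Terms such as local ring and field are meant in the graded sense.

\begin{Lemma}\label{lattices}
\begin{enumerate}
\item $R_{i}$ is a complete regular local ring, with $R_{i}/x=E_{*}/I_{i+1}$
and $R_{i}[x^{-1}]=\pi_{*}tE/I_{i}$. In particular $\pi_{*}tE/I_{n}$ is a
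field.
\item For $i<n$ we have $v_{i}=x^{2^{i}}z_{i}$ with $z_{i}$ in the maximal
ideal of $R_{i}$, and for $m\in\Z$ the sequence
\[
0\longrightarrow x^{m}R_{i}\overset{v_{i}}{\longrightarrow}
x^{m+2^{i}}R_{i}\longrightarrow x^{m+2^{i}}R_{i+1}\longrightarrow0
\]
is exact.
\item $\pi_{*}F^{2m-1}E$ maps isomorphically onto
$x^{m}R_{0}\subset\pi_{*}tE$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Modulo $I_{i}$, the series $[2](x)$ is the formal sum of the terms
$v_{l}x^{2^{l}}$ with $l\geq i$. Hence $[2](x)/x^{2^{i}}=v_{i}U+x^{2^{i}}f$,
where $U$ is a unit and $x^{2^{i+1}}f$ is the formal sum of the terms with
$l>i$. This element is a regular parameter, which gives (1). For (2) take
$z_{i}=-f/U$. Then $R_{i}/z_{i}=R_{i+1}$, and $z_{i}$ is nonzero because the
dimension drops. For (3), the Thom isomorphism identifies
$\pi_{*}F^{2m-1}E$ with the ideal $(x)$ of $E_{*}\psb{x}/[2](x)$ times the Thom
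class $x^{m-1}$. That ideal is free of rank one over $R_{0}$.
\end{proof}

\subsection{A nilpotence lemma}

We use the nilpotence theorem \cite{DHS,HS} in the following form \cite{HPS}.
For every $\varepsilon>0$ there is a constant $b$ such that, for every finite
connective spectrum $W$, each nonzero element of $\pi_{k}W$ has
Adams--Novikov filtration at most $\varepsilon k+b$.

The next lemma needs an argument because $t$ does not commute with smashing
with $MU$.

\begin{Lemma}\label{nilpotence}
Let $A$ be a ring spectrum. An idempotent $y\in\pi_{0}tA$ which vanishes in
$\pi_{0}t(MU\wedge A)$ is zero.
\end{Lemma}

\begin{proof}
We work with spectra with $C$--action. Represent $y$ by a map
$f\colon S^{-c\sigma}\to A$, with $c\geq0$ so large that the composite to
$MU\wedge A$ is null. Put $V=(c+2)\sigma$ and $U=S(V)_{+}\wedge S^{-c\sigma}$.
This object is built from finitely many free cells, so it is compact. Therefore
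$U\to S^{-c\sigma}\to A$ factors through a finite spectrum $A_{0}$ with trivial
action, in such a way that $U\to MU\wedge A_{0}$ is null. Let $Z$ be the pushout
of $A_{0}\leftarrow U\to S^{-c\sigma}$. Its underlying spectrum is finite, and
$f$ factors through $g\colon S^{-c\sigma}\to Z$. If $J$ is the fibre of
$S\to MU$, then $g$ extends to a map of two-step filtered objects
\[
(U\to S^{-c\sigma})\longrightarrow(J\to S)\wedge Z .
\]

Take the $r$th smash power and look at the $s$th step of the product
filtration. On the right, the maps between consecutive steps become null after
smashing with $MU$, since $J\to S$ does. So the $s$th step maps to
$Z^{\wedge r}$ through $J^{\wedge s}\wedge Z^{\wedge r}$. On the left, the
$s$th step is $(V_{r,s})_{+}\wedge S^{-rc\sigma}$, where $V_{r,s}\subset V^{r}$
consists of the tuples with at least $s$ nonzero entries. Evaluating real
polynomials of degree at most $r-s$ at $r$ distinct points gives a subspace
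$\Lambda\subset\R^{r}$ of dimension $r-s+1$ with
$S(\Lambda\otimes V)\subset V_{r,s}$. It follows that the restriction of
$g^{\wedge r}$ is an element of Adams--Novikov filtration at least $s$ in
$\pi_{0}$ of the finite spectrum
\[
F\bigl(S(\Lambda\otimes V)_{+}\wedge S^{-rc\sigma},\,Z^{\wedge r}\bigr)^{hC}.
\]

The cells of this spectrum have dimension at least $-c'r$, with $c'$
independent of $r$ and $s$. Take $s=\lceil r/(c+2)\rceil$. For large $r$ the
restriction vanishes, by the nilpotence theorem. Since
$\dim\Lambda\otimes V>(c+1)r$, the class $y=y^{r}$ then lifts to some
$\tilde y\in\pi_{0}F^{1}A$. The element $1-\tilde y$ is a unit of
$\pi_{0}A^{hC}$, because its underlying class is $1$. So $1-y$ is a unit, and
$y(1-y)=0$ gives $y=0$.
\end{proof}

\subsection{The telescopic Tate spectrum}

We use the following form of blueshift \cite{HoSa,Kuhn} several times:
\begin{equation}\label{blueshift}
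\text{if $X$ is $L^{f}_{m}$--local, then $tX$ is $L^{f}_{m-1}$--local.}
\end{equation}
Put $\Theta=L_{T(n)}t\ST{h}$.

\begin{Theorem}\label{connected}
The only idempotents in $\pi_{0}\Theta$ are $0$ and $1$.
\end{Theorem}

\begin{proof}
The reduction of $L_{T(n)}tE$ modulo $I_{n}$ has a field as its homotopy, by
Lemma \ref{lattices}. So $\pi_{0}L_{T(n)}tE$ has no idempotents other than $0$
and $1$. It is therefore enough to show that an idempotent $e\in\pi_{0}\Theta$
with zero image there is zero.

The functor $X\mapsto e\cdot L_{T(n)}tX$ on $T(h)$--local spectra is exact, and
it vanishes on $K(h)$--local $E$--modules. These generate all $K(h)$--local
spectra as a thick subcategory, by the theorem of Hopkins and Ravenel
\cite[Proposition 10.10]{Ma}. Hence the functor vanishes on
$L_{T(h)}MU=L_{K(h)}MU$.

Let $A=X\wedge DX$ with $X$ finite of type $n$. By \eqref{blueshift},
$t(A\wedge\ST{h})=A\wedge\Theta$. The fibre of $MU\wedge\ST{h}\to L_{T(h)}MU$
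is $L^{f}_{n}$--local, so \eqref{blueshift} also gives
\[
t(MU\wedge A\wedge\ST{h})=A\wedge L_{T(n)}tL_{T(h)}MU .
\]
The image of $e$ in this ring is zero. By Lemma \ref{nilpotence}, $e$ vanishes
in $A\wedge\Theta$. Thus $A\wedge e\Theta$ is contractible, and $e\Theta$ is
contractible because it is $T(n)$--local.
\end{proof}

\section{Classes from Eilenberg--Mac\,Lane spaces}\label{sec:EM}

\subsection{The classes $\xi_{n}$}

Let $K_{n}=K(\Z/2,n)$. We need two results of Carmeli, Schlank and Yanovski.
The spectrum $\Sigma^{\infty}K_{n}$ is $L^{f}_{n-1}$--acyclic \cite{CSY1}. And
there is an equivalence of $E_{\infty}$ rings
\begin{equation}\label{cyclotomic}
L_{T(n)}\Sigma^{\infty}_{+}K_{n}\simeq\ST{n}\times\ST{n}
\end{equation}
whose first component is the augmentation \cite{CSY2}. The second factor is the
height $n$ cyclotomic extension of order $2$, whose Galois group
$(\Z/2)^{\times}$ is trivial. Write $\omega_{n}$ for the second component.

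The restriction of $\omega_{n}$ to $\Sigma^{\infty}K_{n}$ lifts uniquely to an
$L^{f}_{n}$--equivalence
\[
\theta_{n}\colon\Sigma^{\infty}K_{n}\longrightarrow
C_{n-1}\wedge\ST{n}=M_{n}.
\]
Let $\iota_{n}\colon S^{n}\to K_{n}$ be the fundamental class, and define
$\xi_{n}=\theta_{n}\iota_{n}\in\pi_{n}M_{n}$. Then $2\xi_{n}=0$. Recall that
\[
BP_{*}M_{n}=\Sigma^{-n}v_{n}^{-1}BP_{*}/(v_{0}^{\infty},\dots,v_{n-1}^{\infty}).
\]

\begin{Lemma}\label{hurewicz}
The $BP$--Hurewicz image of $\xi_{n}$ is $v_{n}/(v_{0}v_{1}\cdots v_{n-1})$.
\end{Lemma}

\begin{proof}
The annihilator of $\iota_{n}\in BP_{n}K_{n}$ is $I_{n}$. This is the theorem
by which Ravenel and Wilson proved the Conner--Floyd conjecture \cite{RW}; for
$p=2$ see the appendix of \cite{JW}. The map $\theta_{n}$ induces an
isomorphism on $v_{n}^{-1}BP_{*}$. So the Hurewicz image of $\xi_{n}$ is a
nonzero primitive killed by $I_{n}$. The primitives of
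$v_{n}^{-1}BP_{*}/I_{n}$ are $\F_{2}[v_{n}^{\pm1}]$, and the degree determines
the power of $v_{n}$.
\end{proof}

\subsection{Comparison of consecutive heights}

We now use genuine $C$--spectra, with geometric fixed points $\Phi$. A finite
$C$--spectrum has \emph{type} $(a,b)$ if its underlying spectrum has type $a$
and its geometric fixed points have type $b$. There are finite $C$--spectra of
type $(m+1,m)$ for all $m$ \cite{BS}.

Let $\cC$ be the fibre of the finite localization of the equivariant sphere away
from the finite $C$--spectra of type at least $(h,n)$. We may write
\begin{equation}\label{tower}
\cC=\colim\,(Y_{1}\to Y_{2}\to\cdots)
\end{equation}
with each $Y_{r}$ finite of type exactly $(h,n)$; if necessary, add to each
term a summand of that type on which the maps are zero. Let $\cL$ be finite
localization away from type at least $(h+1,h)$, and put $\cM=\cL\cC$. Finite
localizations are compatible with restriction and with $\Phi$. So the
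underlying spectra of $\cC$, $\cL S$ and $\cM$ are $C_{n}$, $L^{f}_{h}S$ and
$M_{h}$, with trivial action. Their geometric fixed points are $C_{n-1}$,
$L^{f}_{n}S$ and $M_{n}$.

\begin{Proposition}\label{xi-tilde}
There is a map $\tilde\xi\colon S^{n+\sigma}\to\cM$ with underlying class
$\xi_{h}$ and with $\Phi\tilde\xi=\xi_{n}$.
\end{Proposition}

\begin{proof}
Let $\kappa\colon M_{n}\to tM_{h}$ be the map from $\Phi\cM$ to the Tate
spectrum of $\cM$. Since $F^{1}X=F(BC,X)$ is the spectrum of based maps, the
cup product $K_{n}\wedge BC\to K_{h}$ followed by $\theta_{h}$ gives a map
\[
\lambda\colon\Sigma^{\infty}K_{n}\longrightarrow F^{1}M_{h}.
\]
The leading term is restriction to $S^{1}\subset BC$, so
$\ell(\lambda\iota_{n})=\xi_{h}$. By the Tate square for
$\Sigma^{-\sigma}\cM$, it suffices to prove that $\lambda$ and
$\kappa\theta_{n}$ agree as maps to $tM_{h}$.

By \eqref{blueshift}, the composite $tM_{h}\to t\ST{h}\to\Theta$ has
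$L^{f}_{n-1}$--local fibre. As $\Sigma^{\infty}K_{n}$ is
$L^{f}_{n-1}$--acyclic,
\begin{equation}\label{maps-agree}
[\Sigma^{\infty}K_{n},tM_{h}]\cong[\Sigma^{\infty}K_{n},\Theta].
\end{equation}
The map $\kappa$ is compatible with the unital map
$L^{f}_{n}S\to tL^{f}_{h}S$ coming from $\cL S$. So in $\Theta$ the map
$\kappa\theta_{n}$ becomes $\omega_{n}$ followed by the unit
$\ST{n}\to\Theta$.

On the other hand, the adjoint $K_{n}\to\mathrm{Map}(BC,K_{h})$ of the cup
product is an infinite loop map. So in $\Theta$ the map $\lambda$ becomes the
restriction of the ring map
\[
\Sigma^{\infty}_{+}K_{n}\longrightarrow(\Sigma^{\infty}_{+}K_{h})^{hC}
\overset{\omega_{h}}{\longrightarrow}\ST{h}^{hC}\longrightarrow\Theta .
\]
By \eqref{cyclotomic} this restriction is $e\cdot\omega_{n}$ for an idempotent
$e\in\pi_{0}\Theta$. By Theorem \ref{connected} we need only exclude $e=0$.

If $e=0$, then $\lambda$ vanishes in $tM_{h}$ by \eqref{maps-agree}. So
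$\xi_{h}$ is $1$--negligible, and dies on the bottom cell of
$P_{-2}\wedge M_{h}$. But the Thom class splits off that cell after smashing
with $BP$. This contradicts Lemma \ref{hurewicz}.
\end{proof}

Thus the Tate construction takes the primitive root of unity $\omega_{n+1}$ to
$\omega_{n}$. Ragimov \cite{Rag} has proved a related statement for universal
semiadditive characters.

\section{Periodic families and their lifts}\label{sec:families}

\subsection{The family of a monochromatic class}

The spectrum $C_{n-1}$ is a filtered colimit of finite spectra of type $n$. So
a class $\xi\in\pi_{k}M_{n}$ has a \emph{presentation}. This consists of a
finite spectrum $X$ of type $n$, a map $\partial\colon X\to C_{n-1}$, a
$v_{n}$--self map $v$ of $X$ of some degree $d|v_{n}|$, and a class
$u\in\pi_{*}X$ with $\xi=\partial(v^{-1}u)$. We take $v$ to induce
multiplication by $v_{n}^{d}$ on $BP_{*}X$, as we may after passing to a power
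\cite{HS,HoSt}. For $j\in d\Z$ define
\[
\xi[j]=\partial(v^{j/d-1}u)\in\pi_{k+j|v_{n}|}M_{n}.
\]
When $j>0$ the same formula defines a class in $\pi_{*}C_{n-1}$, and so in
$\pi_{*}S$. We denote these by $\xi[j]$ too.

Every map between finite spectra of type $n$ commutes with suitable powers of
their $v_{n}$--self maps \cite{HS}. Hence two presentations give the same
classes when $j$ is sufficiently divisible. Fix a presentation of each
$\xi_{n}$, and for $t>1$ in its range put
\[
g_{n}(t)=\xi_{n}[t-1]\in\pi_{n+(t-1)|v_{n}|}S .
\]

\subsection{Equivariant self-maps}

Put $\gamma=|v_{n}|+2^{h}\sigma\in RO(C)$. Its dimension is $|v_{h}|$. We use
the case $C=\Z/2$ of the equivariant periodicity theorem.

\begin{Theorem}[\cite{BHLM}]\label{periodicity}
A finite $C$--spectrum $Y$ of type $(h,n)$ admits a map
$z\colon\Sigma^{d\gamma}Y\to Y$, for some $d>0$, whose underlying map is a
$v_{h}$--self map and for which $\Phi z$ is a $v_{n}$--self map.
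\end{Theorem}

For $j\in\Z$ write
\[
k_{j}=n+j|v_{n}|,\qquad N_{j}=1+2^{h}j .
\]

\begin{Theorem}\label{lifts}
Let $j=t-1$ be positive and sufficiently divisible.
\begin{enumerate}
\item The element $g_{n}(t)$ is killed by $2$ and maps to zero in
$L^{f}_{n-1}S$. It has Adams--Novikov filtration at least $n$, and it is
represented on the $n$--line by the permanent cycle $\alpha^{(n)}_{t}$.
\item There is a $C$--map $S^{k_{j}+N_{j}\sigma}\to S$ with geometric fixed
points $g_{n}(t)$ and underlying map $g_{h}(t)$. In particular $g_{n}(t)$ has a
lift to $\pi_{k_{j}}F^{N_{j}}S$ with leading term $g_{h}(t)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We have $2\xi_{n}=0$, and $g_{n}(t)$ comes from $C_{n-1}$. By Lemma
\ref{hurewicz}, its Hurewicz image in $BP_{*}C_{n-1}\subset BP_{*}M_{n}$ is
$v_{n}^{t}/(v_{0}\cdots v_{n-1})$. The geometric boundary theorem
\cite[2.3.4]{Green}, applied to the tower $C_{n-1}\to\dots\to C_{0}\to S$, now
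gives (1).

The class $\tilde\xi$ of Proposition \ref{xi-tilde} factors through $\cL Y$ for
some term $\partial\colon Y\to\cC$ of \eqref{tower}. Let $z$ be as in Theorem
\ref{periodicity}. Then $\cL Y\simeq z^{-1}Y$, as one checks on underlying
spectra and on geometric fixed points. After replacing $z$ by a power, we have
$\tilde\xi=\partial(z^{-1}u)$ for some $u\colon S^{n+\sigma+d\gamma}\to Y$. The
underlying data of $(Y,\partial,z,u)$ present $\xi_{h}$, and their geometric
fixed points present $\xi_{n}$. So $\partial z^{j/d-1}u$, followed by
$\cC\to S$, is the map required in (2).
\end{proof}

\section{Calculations in negative degrees}\label{sec:negative}

Let $G$ be the automorphism group of the Honda law of height $h$ over $\F$.
Group cohomology is continuous, and $q$ denotes internal degree.

\subsection{A vanishing range}

The first input is the coefficient theorem of \cite{OAI}. We use it for powers
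of the periodicity line, and for their tensor products with the functions on the
scheme of $2$--division points.

\begin{Theorem}[\cite{OAI}]\label{finite}
At every height, and for all integers $s$ and $q$, the groups
$H^{s}(G,E_{q}/2)$ and $H^{s}(G,E^{-q}(BC)/2)$ are finite.
\end{Theorem}

By the long exact sequences for multiplication by $v_{i}$, we may replace $(2)$
here by $I_{i}$ for $1\le i\le h$. For $1\le i\le n$, the ideal $(x^{2^{i}})$
of $E^{*}(BC)/I_{i}$ is $x^{2^{i}}R_{i}$, and the quotient is a finite
extension of shifts of $E_{*}/I_{i}$. Also
\begin{equation}\label{layers}
(x^{m}R_{i}/x^{m+1}R_{i})_{q}\cong(E_{*}/I_{i+1})_{q+2m}
\end{equation}
as $G$--modules. So $H^{s}(G,(x^{m}R_{i})_{q})$ is finite for $1\le i\le n$ and
all $s$, $q$, $m$.

Finiteness will be used as follows. Let $M$ be one of these compact modules,
with its adic filtration by submodules $M_{r}$ of finite index. Since $G$ is a
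compact $2$--adic Lie group, $H^{s}(G,M)=\lim H^{s}(G,M/M_{r})$. Therefore
\begin{equation}\label{deep}
\text{if $H^{s}(G,M)$ is finite, then $H^{s}(G,M_{r})\to H^{s}(G,M)$ is zero
for large $r$.}
\end{equation}

\begin{Lemma}\label{vanishing}
If $0\le i\le h$ and $s<h-i$, then $H^{s}(G,(E_{*}/I_{i})_{q})=0$ for all
sufficiently negative $q$. This holds at every height $h\ge1$.
\end{Lemma}

\begin{proof}
We induct on $s$, for all $i$ at once; there is nothing to prove for $s<0$. By
the case $(s-1,i+1)$ there is a $q_{0}<0$ such that
\[
v_{i}\colon H^{s}(G,(E_{*}/I_{i})_{q-|v_{i}|})\longrightarrow
H^{s}(G,(E_{*}/I_{i})_{q})
\]
is injective for $q\le q_{0}$.

Suppose $i=0$. The central element $3\in G$ acts on $E_{q}$ by $3^{\pm q/2}$
and acts trivially on cohomology. So the group is killed by a power of $2$.
Since $2$ is injective on it, it is zero.

Suppose $i>0$. For $q_{0}-|v_{i}|<q\le q_{0}$, multiplication by $v_{i}^{r}$
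embeds the group in degree $q-r|v_{i}|$ in the finite group in degree $q$. By
\eqref{deep} this embedding is zero for large $r$.
\end{proof}

Let $E^{\bullet}$ be the cosimplicial spectrum of continuous cochains on $G$
with values in $E$, and put $\hS=\Tot E^{\bullet}$. This is a finite wedge of
copies of $L_{K(h)}S$ \cite{DH}, and its $\Tot$ tower is pro-constant
\cite{Ma}. A class in the homotopy of a totalization has \emph{filtration at
least $s$} if it vanishes in $\Tot_{s-1}$. The map $S\to\hS$ does not lower
Adams--Novikov filtration.

\begin{Lemma}\label{exact-filtration}
For $j$ sufficiently negative, the image of $\xi_{h}[j]$ in $\pi_{*}\hS$ has
filtration exactly $h$.
\end{Lemma}

\begin{proof}
As in Theorem \ref{lifts}, the class is represented in $H^{h}(G,E_{*})$ by the
image of $v_{h}^{j+1}$ under the connecting maps
\[
H^{h-i-1}(G,E_{*}/I_{i+1})\longrightarrow H^{h-i}(G,E_{*}/I_{i}).
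\]
By Lemma \ref{vanishing} these maps are injective in the degrees in question,
and the sources of all differentials into this bidegree are zero.
\end{proof}

\subsection{An equivariant Chern character}

We need a target of height $n$ for $tE$, like the one in \cite{AMS}, on which
the action of the stabilizer group is understood. Let $E'$ and $G'$ be the
analogues of $E$ and $G$ at height $n$.

\begin{Proposition}\label{B}
There are a cosimplicial $K(n)$--local $E_{\infty}$ ring $B^{\bullet}$ and a
map of cosimplicial rings $tE^{\bullet}\to B^{\bullet}$ such that:
\begin{enumerate}
\item each $B^{s}$ is nonzero, even periodic and Landweber exact;
\item the groups $H^{s}((\pi_{*}B^{\bullet}/I_{n})_{q})$ are finite;
\item for $0\le i\le n$ and $s<n-i$, the group
$H^{s}((\pi_{*}B^{\bullet}/I_{i})_{q})$ vanishes for all sufficiently negative
$q$.
\end{enumerate}
\end{Proposition}

\begin{proof}
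Huang \cite[Sections 3 and 4]{Huang} proves that the Tate-valued Frobenius of
$E$, and of each of its $K(h)$--local smash powers, becomes an equivalence on
reducing modulo $I_{n}$ and localizing at height $n$. The Frobenius is natural,
so it gives an equivalence
$L_{K(n)}E^{\bullet}\simeq L_{K(n)}tE^{\bullet}$.

Let $SG\subset G$ be the kernel of the determinant, and put
$\Gamma=SG\times G'$. Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou
\cite{BMR} construct a Lubin--Tate spectrum $\widehat{\mathbf B}$ of height $n$
whose residue field is a perfectoid field $\widehat L$. It has a continuous
action of $\Gamma$, in the solid sense, and receives equivariant ring maps from
$E$ and $E'$. Its value on a profinite set $T$ is the Lubin--Tate spectrum of
the perfect ring of continuous functions from $T$ to $\widehat L$. Their main
algebraic theorem states that
\begin{equation}\label{sphere}
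H^{s}(SG,\widehat L)\cong
\begin{cases}\F&\text{for $s=0$ and $s=h$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $B^{\bullet}$ be the cochains on $\Gamma$ with values in
$\widehat{\mathbf B}$, and use the map
\[
tE^{\bullet}\longrightarrow L_{K(n)}tE^{\bullet}\simeq
L_{K(n)}E^{\bullet}\longrightarrow B^{\bullet}.
\]
Then (1) holds. The Hochschild--Serre spectral sequence and \eqref{sphere} give
(2). They also show that the cone of
$C^{\bullet}(G',E'_{*}/I_{i})\to\pi_{*}B^{\bullet}/I_{i}$ has no cohomology in
degrees below $h$ when $i=n$. Both sides are $I_{n}$--complete, so the same
follows for all $i\le n$ by downward induction. Now (3) is Lemma
\ref{vanishing} at height $n$.
\end{proof}

\subsection{Injectivity on the lattices}

Put $\rho=2^{n}/|v_{n}|$. By Lemma \ref{lattices} there are maps of complexes
\[
C^{\bullet}(G,(x^{m}R_{i})_{q})\longrightarrow
(\pi_{*}B^{\bullet}/I_{i})_{q}.
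\]
Write $Q_{i}(q,m)$ for the cone.

\begin{Proposition}\label{cone}
Let $b\geq1$. If $0\le i\le n$ and $s<n-i$, then $H^{s}Q_{i}(q,m)=0$ whenever
$|m-\rho q|\le b$ and $q$ is sufficiently negative.
\end{Proposition}

\begin{proof}
We induct on $s$, for all $i$ and $b$ at once. The claim is trivial for
$s<-1$. For $i=n$ and $s=-1$ it holds because $x^{m}R_{n}$ lies in the field
$\pi_{*}tE/I_{n}$, which embeds in $\pi_{*}B^{0}/I_{n}$. So let $i<n$.

Multiplication by $v_{i}$ and the inclusions of lattices induce maps
\begin{align*}
v_{i}&\colon H^{s}Q_{i}(q,m)\longrightarrow H^{s}Q_{i}(q+|v_{i}|,m+2^{i}),\\
a&\colon H^{s}Q_{i}(q,m+1)\longrightarrow H^{s}Q_{i}(q,m).
\end{align*}
By Lemma \ref{lattices}(2), the kernel of the first is a quotient of
$H^{s-1}Q_{i+1}(q+|v_{i}|,m+2^{i})$. By \eqref{layers}, the kernel of the second
is a quotient of $H^{s}(G,(E_{*}/I_{i+1})_{q+2m})$, and $s<h-(i+1)$. So by
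induction and Lemma \ref{vanishing}, there is a $q_{0}<0$ such that both maps
are injective within the region
\[
q\le q_{0},\qquad |m-\rho q|\le b+1 .
\]
By Proposition \ref{B}(3) we may also assume that, in this region,
\begin{equation}\label{embed}
H^{s}Q_{i}(q,m)\subset H^{s+1}(G,(x^{m}R_{i})_{q}).
\end{equation}
Now suppose $|m-\rho q|\le b$ and $q\le q_{0}$.

If $i=0$, then $2=a\circ v_{0}$ is injective on $H^{s}Q_{0}(q,m)$. The central
element $3\in G$ fixes the $2$--division points, so it acts on $\pi_{q}tE$ by
the scalar $3^{\pm q/2}$. The right side of \eqref{embed} is therefore killed by
a power of $2$, and the left side is zero.

If $i>0$, note that $v_{i}$ increases $m-\rho q$ by
\[
2^{i}-\rho|v_{i}|=\frac{2^{n}-2^{i}}{2^{n}-1},
\]
which lies between $0$ and $1$, while $a$ decreases it by $1$. Apply $v_{i}$
repeatedly, and apply $a$ whenever $m-\rho q$ exceeds $b$. Stop on reaching a
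pair $(q',m')$ with $q_{0}-|v_{i}|<q'\le q_{0}$ and $|m'-\rho q'|\le b$. There
are only finitely many such pairs. We have embedded $H^{s}Q_{i}(q,m)$ in the
finite group $H^{s+1}(G,(x^{m'}R_{i})_{q'})$. If $v_{i}$ was applied $r$ times,
the embedding factors through the cohomology of the submodule
$z_{i}^{r}x^{m'}R_{i}$. When $q$ is sufficiently negative $r$ is large, and the
embedding is zero by \eqref{deep}.
\end{proof}

\section{The root invariants}\label{sec:root}

\subsection{From negative to positive indices}

Let $X_{r}=DY_{r}$ be the duals of the terms of \eqref{tower}. They form a
tower of finite $C$--spectra of type $(h,n)$ under $S$. We have
\[
\lim_{r}Z\wedge X_{r}=Z,\qquad\lim_{r}Z'\wedge\Phi X_{r}=Z'
\]
for $K(h)$--local $Z$ and $K(n)$--local $Z'$. In this subsection $X_{r}$ is
regarded as a spectrum with $C$--action unless $\Phi$ is applied.

\begin{Lemma}\label{compact}
\begin{enumerate}
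\item The groups $\pi_{k}F^{N}(\hS\wedge X_{r})$ are finite.
\item If a class in $\pi_{*}\Tot E^{\bullet}$ has filtration at least $s+2$ in
every $\Tot(E^{\bullet}\wedge X_{r})$, then it has filtration at least $s+1$.
The same holds with $B^{\bullet}$ and $\Phi X_{r}$ in place of $E^{\bullet}$
and $X_{r}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $X=S$ and $X=C_{+}$, the spectrum $(\hS/2\wedge X)^{hC}$ has finite
homotopy groups, by Theorem \ref{finite} and the pro-constancy of the $\Tot$
tower. Hence this holds for every finite $C$--spectrum $X$. A power of $2$ kills
$X_{r}$, so (1) follows.

The $E_{2}$--term of $E^{\bullet}\wedge X_{r}$ is finite in each bidegree. So
is that of $B^{\bullet}\wedge\Phi X_{r}$, by Proposition \ref{B}(2) and the
Landweber filtration theorem. In either case the maps
$\pi_{k}\Tot_{s+1}\to\pi_{k}\Tot_{s}$ have finite image, and so they induce
zero on $\lim^{1}$ over $r$. By the Milnor sequence, the image of the given
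class in $\Tot_{s+1}$ lies in the $\lim^{1}$ term. Its image in $\Tot_{s}$ is
therefore zero.
\end{proof}

\begin{Proposition}\label{not-negligible}
Let $j_{0}$ be sufficiently negative and in the range where $\xi_{h}[j_{0}]$ is
defined. Then there is a modulus $M$ with the following property. For
$j\equiv j_{0}\pmod M$, there is no $w\in\pi_{k_{j}}F^{N_{j}}\hS$ such that $w$
vanishes in $t\hS$ and $\ell(w)-\xi_{h}[j]$ has filtration at least $h+2$.
\end{Proposition}

\begin{proof}
Let $W_{r}(j)$ be the set of $w\in\pi_{k_{j}}F^{N_{j}}(\hS\wedge X_{r})$ such
that $w$ vanishes in $t(\hS\wedge X_{r})$, and $\ell(w)-\xi_{h}[j]$ has
filtration at least $h+2$ in $\Tot(E^{\bullet}\wedge X_{r})$. We first show
that $W_{r}(j_{0})$ is empty for some $r$. Write $k=k_{j_{0}}$ and
$N=N_{j_{0}}=2m-1$.

Suppose not. The sets $W_{r}(j_{0})$ are finite by Lemma \ref{compact}(1), so
their inverse limit is nonempty. An element of the limit comes from a class
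$w\in\pi_{k}F^{N}\hS$. Since $X_{r}$ is a finite $C$--spectrum,
$t(\hS\wedge X_{r})=t\hS\wedge\Phi X_{r}$. So Lemma \ref{compact}(2) shows
that:
\begin{enumerate}
\item[(a)] $\ell(w)-\xi_{h}[j_{0}]\in\pi_{*}\hS$ has filtration at least $h+1$;
\item[(b)] the image of $w$ in $\pi_{k}\Tot B^{\bullet}$ has infinite
filtration.
\end{enumerate}

Compare the spectral sequences of $F^{N}E^{\bullet}$ and $B^{\bullet}$. By
Lemma \ref{lattices}(3), the map of $E_{2}$--terms is
\[
H^{s}(G,(x^{m}R_{0})_{q})\longrightarrow H^{s}(\pi_{q}B^{\bullet}).
\]
We need it only for $0\le s\le n$ and $q-s\in\{k,k+1\}$. The number
$m-\rho k=1-\rho n$ does not depend on $j_{0}$. So for $j_{0}$ sufficiently
negative, Proposition \ref{cone} shows that the map is injective in these
bidegrees. By Proposition \ref{B}(3) its target vanishes for $s<n$.

It follows that $w$ has filtration at least $n$. If it had filtration exactly
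$n$, its image in $\pi_{k}\Tot B^{\bullet}$ would be represented by a nonzero
class on the $n$--line, which no differential can hit. That contradicts (b).
Since $k\equiv n\pmod 2$ and $q$ must be even, $w$ has filtration at least
$n+2=h+1$. The same is then true of $\ell(w)$, and by (a) of $\xi_{h}[j_{0}]$.
This contradicts Lemma \ref{exact-filtration}.

Fix $r$ with $W_{r}(j_{0})$ empty, and let
$z\colon\Sigma^{d\gamma}X_{r}\to X_{r}$ be as in Theorem \ref{periodicity}. It
induces an equivalence on $E^{\bullet}\wedge X_{r}$, as a cosimplicial spectrum
with $C$--action. Let $X$ be the finite spectrum in our presentation of
$\xi_{h}$. The composite $X\to S\to X_{r}$ is a map between finite spectra of
type $h$, so it commutes with suitable powers of their self-maps. Hence there
is a multiple $M$ of $d$ such that
\[
z^{(j-j_{0})/d}\,\xi_{h}[j_{0}]=\xi_{h}[j]\quad\text{in }
\pi_{*}(\hS\wedge X_{r})
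\]
whenever $j\equiv j_{0}\pmod M$. For these $j$, the equivalence
$z^{(j-j_{0})/d}$ carries $W_{r}(j_{0})$ bijectively onto $W_{r}(j)$. So
$W_{r}(j)$ is empty. A class $w$ as in the statement would give an element of
it.
\end{proof}

\subsection{The first step}

\begin{Lemma}\label{first}
If $j=t-1$ is positive and sufficiently divisible, then
$g_{1}(t)\in R(2^{t})$. This element is detected by $\alpha_{t}$ and is nonzero
in $\pi_{*}L_{K(1)}S$.
\end{Lemma}

\begin{proof}
The group $\pi_{0}M_{1}$ has order two, with generator $y$ say, and
$\pi_{1}M_{1}=\Z/2\{\eta\}\oplus\Z/2\{\eta y\}$; see \cite[Section 8]{Loc}. By
Lemma \ref{hurewicz}, $\xi_{1}$ is $\eta$ or $\eta+\eta y$. The class $\eta[j]$
is Adams's element $\mu_{2j+1}$, and Mahowald and Ravenel
\cite[Theorem 2.17]{MR} show that it lies in $R(2^{j+1})$ when $4$ divides $j$.

For such $j$, the third cell of $P_{-2j-2}$ is attached to the wedge of the
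first two by $(\eta,2)$. As $2y[j]=0$, the class $\eta\,y[j]$ dies on the
bottom cell. So it is $(2j+1)$--negligible, and $g_{1}(t)\in R(2^{t})$ in
either case. The class $\eta\,y[j]$ vanishes in $KO_{*}$ and $\mu_{2j+1}$ does
not. Finally $\alpha_{t}$ is nonzero on the $1$--line, where it cannot be hit
by a differential.
\end{proof}

\subsection{The chain of root invariants}

Put $g_{0}(t)=2^{t}$.

\begin{Theorem}\label{main}
For every $n\geq1$ there is a positive integer $K$ with the following property.
For each integer $l\geq1$ there is a positive multiple $M$ of $K$ such that,
for all $t>1$ with
\[
t\equiv1-lK\pmod M
\]
and all $1\le i\le n$:
\begin{enumerate}
\item $g_{i}(t)\in R(g_{i-1}(t))$;
\item $g_{i}(t)$ has order two and is detected by $\alpha^{(i)}_{t}$;
\item $g_{i}(t)$ maps to zero in $\pi_{*}L_{i-1}S$ and has nonzero image in
$\pi_{*}L_{K(i)}S$.
\end{enumerate}
\end{Theorem}

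\begin{proof}
Choose $K$ so that Lemma \ref{first}, and Theorem \ref{lifts} at all heights up
to $n$, hold for every positive multiple $j$ of $K$. Take it so large that
Proposition \ref{not-negligible} applies, for $2\le h\le n$, to every negative
multiple of $K$. Given $l$, put $j_{0}=-lK$. Let $M$ be a common multiple of $K$
and of the moduli which that proposition provides.

The case $i=1$ is Lemma \ref{first} together with Theorem \ref{lifts}(1). Let
$i=h\geq2$ and $j=t-1$. By Theorem \ref{lifts}(2), $g_{h-1}(t)$ has a lift to
$F^{N_{j}}S$ with leading term $g_{h}(t)$. By Proposition
\ref{not-negligible}, $g_{h}(t)$ is not $N_{j}$--negligible, even in $\hS$. So
(1) follows from \eqref{criterion}.

Taking $w=0$ in Proposition \ref{not-negligible} shows that $g_{h}(t)$ has
filtration less than $h+2$ in $\pi_{*}\hS$. In particular it is nonzero in
$\pi_{*}L_{K(h)}S$. Its Adams--Novikov filtration is at least $h$, less than
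$h+2$, and congruent to its stem modulo $2$. So it equals $h$. Now (2) and (3)
follow from Theorem \ref{lifts}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS} M. Ando, J. Morava and H. Sadofsky, \emph{Completions of
$\Z/(p)$--Tate cohomology of periodic spectra}, Geom. Topol. 2 (1998),
145--174.

\bibitem{BS} P. Balmer and B. Sanders, \emph{The spectrum of the equivariant
stable homotopy category of a finite group}, Invent. Math. 208 (2017),
283--326.

\bibitem{BMR} T. Barthel, L. Mann, R. Ray, T. M. Schlank, A. Senger,
J. Weinstein and X. Zhou, \emph{On the chromatic splitting conjecture in
coheight 1}, arXiv:2611.27879.

\bibitem{Be1} M. Behrens, \emph{Root invariants in the Adams spectral
sequence}, Trans. Amer. Math. Soc. 358 (2006), 4279--4341.

\bibitem{Be2} M. Behrens, \emph{Some root invariants at the prime 2}, Geom.
Topol. Monogr. 10 (2007), 1--40.

\bibitem{BC} M. Behrens and J. Carlisle, \emph{Periodic phenomena in
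equivariant stable homotopy theory}, arXiv:2406.19352.

\bibitem{BHLM} R. Burklund, M. Hausmann, I. Levy and L. Meier,
\emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

\bibitem{CSY1} S. Carmeli, T. M. Schlank and L. Yanovski, \emph{Ambidexterity
in chromatic homotopy theory}, Invent. Math. 228 (2022), 1145--1254.

\bibitem{CSY2} S. Carmeli, T. M. Schlank and L. Yanovski, \emph{Chromatic
cyclotomic extensions}, arXiv:2103.02471.

\bibitem{DH} E. S. Devinatz and M. J. Hopkins, \emph{Homotopy fixed point
spectra for closed subgroups of the Morava stabilizer groups}, Topology 43
(2004), 1--47.

\bibitem{DHS} E. S. Devinatz, M. J. Hopkins and J. H. Smith, \emph{Nilpotence
and stable homotopy theory I}, Ann. of Math. 128 (1988), 207--241.

\bibitem{GM} J. P. C. Greenlees and J. P. May, \emph{Generalized Tate
cohomology}, Mem. Amer. Math. Soc. 113 (1995), no. 543.

\bibitem{HPS} M. J. Hopkins, J. H. Palmieri and J. H. Smith, \emph{Vanishing
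lines in generalized Adams spectral sequences are generic}, Geom. Topol. 3
(1999), 155--165.

\bibitem{HS} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable
homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

\bibitem{HoSa} M. Hovey and H. Sadofsky, \emph{Tate cohomology lowers chromatic
Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996), 3579--3585.

\bibitem{HoSt} M. Hovey and N. P. Strickland, \emph{Morava $K$-theories and
localisation}, Mem. Amer. Math. Soc. 139 (1999), no. 666.

\bibitem{Huang} P. Huang, \emph{Tate Frobenius and chromatic blueshift for
finite spectra}, arXiv:2610.31806.

\bibitem{JW} D. C. Johnson and W. S. Wilson, \emph{The Brown--Peterson homology
of elementary $p$-groups}, Amer. J. Math. 107 (1985), 427--453.

\bibitem{Kuhn} N. J. Kuhn, \emph{Tate cohomology and periodic localization of
polynomial functors}, Invent. Math. 157 (2004), 345--370.

\bibitem{Lin} W. H. Lin, \emph{On conjectures of Mahowald, Segal and Sullivan},
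Math. Proc. Cambridge Philos. Soc. 87 (1980), 449--458.

\bibitem{MR} M. E. Mahowald and D. C. Ravenel, \emph{The root invariant in
homotopy theory}, Topology 32 (1993), 865--898.

\bibitem{MS} M. Mahowald and P. Shick, \emph{Root invariants and periodicity in
stable homotopy theory}, Bull. London Math. Soc. 20 (1988), 262--266.

\bibitem{Ma} A. Mathew, \emph{The Galois group of a stable homotopy theory},
Adv. Math. 291 (2016), 403--541.

\bibitem{MRW} H. R. Miller, D. C. Ravenel and W. S. Wilson, \emph{Periodic
phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. 106 (1977),
469--516.

\bibitem{OAI} OpenAI, \emph{Finite generation for the $K(n)$-local sphere},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Q} J. D. Quigley, \emph{$\mathit{tmf}$-based Mahowald invariants},
arXiv:1911.07975.

\bibitem{Rag} S. Ragimov, \emph{Higher semiadditive character theory},
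arXiv:2607.07431.

\bibitem{Loc} D. C. Ravenel, \emph{Localization with respect to certain
periodic homology theories}, Amer. J. Math. 106 (1984), 351--414.

\bibitem{Green} D. C. Ravenel, \emph{Complex cobordism and stable homotopy
groups of spheres}, Academic Press, 1986.

\bibitem{RW} D. C. Ravenel and W. S. Wilson, \emph{The Morava $K$-theories of
Eilenberg--Mac\,Lane spaces and the Conner--Floyd conjecture}, Amer. J. Math.
102 (1980), 691--748.

\bibitem{Sad} H. Sadofsky, \emph{The root invariant and $v_{1}$-periodic
families}, Topology 31 (1992), 65--111.

\end{thebibliography}

\end{document}
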